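\documentclass{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\PPAD}{\ensuremath{\mathsf{PPAD}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\port}{port}

\title{On the Complexity of Reaching Nash Equilibria\\ with Independent Payoffs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Players who know only their own payoffs may need exponentially long to reach a Nash equilibrium. But what if their payoffs are drawn \emph{independently}, from commonly known priors? This is the standard setting of Bayesian learning, where beliefs are known to converge to equilibrium. Hart and Mansour proved that independence does not make \emph{pure} equilibria easy to reach. For mixed equilibria, which exist in every game, the known lower bounds rely on payoffs that are tailored to one another. We show that independence does not help here either. For every $\eps<1/4$, there is a product prior on $n$-player binary-action games under which reaching an $\eps$-Nash equilibrium takes $2^{n^{c}}$ bits of communication, for an absolute constant $c>0$. Consequently every uncoupled learning dynamic, Bayesian or not, needs $2^{n^{\Omega(1)}}$ periods on average. For two players with $N$ actions each and $\eps=1/\polylog N$, we prove a lower bound of $N^2/\polylog N$ bits under a product prior. This is tight up to the polylogarithmic factor: nothing is substantially better than announcing the whole game. The proofs turn independent random tables into a directed path whose other end must exist but cannot be found, and then into a vector field that the players can evaluate without sharing any table.
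\end{abstract}

\section{Introduction}

Nash's theorem \cite{Nash50} promises an equilibrium in every game, but it does not say how the players are to get there. The difficulty is one of information as much as computation. A player typically knows her own payoffs and nobody else's, so any plausible adjustment process is \emph{uncoupled} \cite{HMC03}. The classical response of game theory to private information is Bayesian: each player's payoffs are drawn independently from a commonly known prior, and the players update their beliefs as they watch each other play. Jordan \cite{Jor91} proved that in this model expectations do converge to the set of Nash equilibria. \emph{How long does it take?}

The tool for such questions is communication complexity \cite{CS04,HM10}, because a period of play reveals only a few bits. Hart and Mansour \cite{HM10} proved lower bounds exponential in the number of players for three problems: reaching a pure equilibrium in the worst case, reaching a pure equilibrium under a product prior, and reaching an exact mixed equilibrium in the worst case. The last of these was later extended to approximate equilibria. Babichenko and Rubinstein \cite{BR17} showed that, for a small constant $\eps$, an $\eps$-Nash equilibrium requires $2^{\Omega(n)}$ bits in $n$-player binary-action games and $N^{\Omega(1)}$ bits in $N\times N$ games. G\"o\"os and Rubinstein \cite{GR18} improved the latter bound to $N^{2-o(1)}$.

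This leaves out the case that matters for Bayesian learning: \emph{mixed equilibria under a product prior}. To our knowledge, no superpolynomial lower bound was known for approximate equilibria in this case. The hard distributions of \cite{BR17,GR18} are strongly correlated, since the players' inputs are chosen so that together they spell out one long path. And correlation can matter a great deal. The communication complexity of set disjointness, for example, drops to roughly its square root on product distributions \cite{BFS86}.

The obstacle is that mixed equilibria always exist. A hard instance must guarantee a solution for \emph{every} combination of inputs and also hide it. But two objects drawn independently tend to be inconsistent in many places, and in the usual constructions each inconsistency creates an equilibrium that is easy to find.

We get around this by deriving the existence of a solution from an algebraic identity that holds for all inputs. A product of $m$ sums, each term of which reads one symbol of a codeword, cancels when it is summed with suitable signs over a linear code. We make the product nonzero at the zero codeword, so it must be nonzero somewhere else. Yet each sum is a random walk that vanishes with noticeable probability, so the other nonzero places are exponentially rare. The code prevents the players from searching for them one symbol at a time.

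\paragraph{Earlier work.} The closest result is that of Fleming et al.\ \cite{F+26}, who proved that \PPAD\ is hard on average relative to a random oracle. This is the query analogue of our Theorem~\ref{thm:search}, and we claim no priority for hardness in the query model. We give a self-contained instance because we need two specific properties: hardness nearly linear in the size of the tables, and a locality property that lets each table belong to a single player. Applying random functions to the symbols of a list-recoverable code is an idea of Yamakawa and Zhandry \cite{YZ22}. Our communication argument follows the analysis of their problem by G\"o\"os, Gur, Jain and Li \cite{GGJL25}, and uses the density-restoring partitions of \cite{GPW17}. The identity is a relative of the Alon--F\"uredi theorem \cite{AF93}, and the involution principle \cite{GM81} turns it into a path. The vector field is a variant of those in \cite{HPV89,Rub15}, and the two-player gadgets are in the style of \cite{DGP09,CDT09}.

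\medskip
Our results are these:
\begin{itemize}[nosep]
\item For every $\eps<1/4$, reaching an $\eps$-Nash equilibrium of an $n$-player binary-action game requires $2^{n^{\Omega(1)}}$ bits under a product prior (Theorem~\ref{thm:many}).
\item The same kind of bound holds for the number of periods of any uncoupled dynamic, even one that only has to pass through an approximate equilibrium once (Corollary~\ref{cor:dyn}).
\item For $N\times N$ games and $\eps=1/\polylog N$, the complexity under the hardest product prior is $N^2$, up to polylogarithmic factors (Theorem~\ref{thm:two}).
\end{itemize}

\noindent After the preliminaries, Section~\ref{sec:search} defines the search problem and Section~\ref{sec:lower} proves that it is hard. Section~\ref{sec:field} converts it into a vector field, and Section~\ref{sec:nash} converts the field into games. The last section discusses what remains open, notably the true exponent for many players.

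\section{Preliminaries}

\subsection*{Games}
Unless stated otherwise, payoffs lie in $[0,1]$. The \emph{regret} of a player at a mixed profile is the most she can gain by deviating. An \emph{$\eps$-Nash equilibrium} is a profile at which all regrets are at most $\eps$. We often use the following fact: if a player has regret at most $\eps$, and one action beats each of her other actions by at least $\Delta$, then she plays the others with total probability at most $\eps/\Delta$.

\subsection*{Priors, Protocols and Dynamics}
A \emph{product prior} is a distribution over games under which the payoff functions of the different players are mutually independent. The prior is commonly known, and each player sees only her own payoff function.

In a \emph{$C$-bit protocol}, the players write at most $C$ bits on a public blackboard. Each player then outputs her own mixed strategy, which she need not announce. Computation is free and randomness is allowed. The protocol \emph{succeeds} if the outputs form an $\eps$-Nash equilibrium. The success probability is taken over the prior and the coins, so in lower bounds we may fix the coins. By Markov's inequality, our bounds also apply to expected communication.

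In an \emph{uncoupled dynamic}, each player chooses a mixed strategy in every period, and the realized actions are publicly observed. Her choice may depend on her own payoffs, the prior, the entire history, and random coins. With $n$ players and binary actions, $T$ periods form an $nT$-bit protocol.

\subsection*{Extractors}
We use one pseudorandom object without proof. Logarithms are to base $2$.

\begin{lemma}[\cite{GUV09}]\label{lem:ext}
For all $\ell\ge 2a$ there is a polynomial-time computable map $\Ext:\{0,1\}^\ell\times[D]\to\{0,1\}^a$, with $D=\poly(\ell)$, that has the following property. If $\sigma$ is uniform on a set of at least $2^{2a}$ strings and $e$ is uniform on $[D]$, then $\Ext(\sigma,e)$ is within statistical distance $1/2$ of uniform.
\end{lemma}

In particular, if $U\subseteq\{0,1\}^a$ and $|U|\le 2^a/4$, then fewer than $2^{2a}$ strings $\sigma$ have $\Ext(\sigma,e)\in U$ for all $e$.

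\section{A Path Made of Independent Tables}\label{sec:search}

Let $a$ be a large integer, and set
\[
s=2a+1,\qquad m=s^9,\qquad k=m(s+1)+1,\qquad t=sk\le 2s^{11}.
\]
Let $q=2^r$ be the power of two in $[s^{15},2s^{15})$, and let $\F$ be the field with $q$ elements.

\paragraph{The code.} We use the Parvaresh--Vardy code \cite{PV05}. Fix an irreducible $\Lambda\in\F[Y]$ of degree $k$. Identify the field $W=\F[Y]/(\Lambda)$ with the polynomials of degree less than $k$. For $x\in W$, let $x_j$ be the polynomial that represents $x^{2^j}$. For $i\in\F$, the $i$-th \emph{symbol} of $x$ is
\[
\sigma_i(x)=\big(x_0(i),\dots,x_{s-1}(i)\big)\in\F^s .
\]
Each $\sigma_i$ is linear over $\F_2$. If $x\ne0$, then $\sigma_i(x)=0$ for fewer than $k$ values of $i$. The first part of the next lemma is the argument of \cite{PV05,GUV09}.

\begin{lemma}\label{lem:code}
\begin{enumerate}[label=(\alph*),nosep]
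\item Let $Z\subseteq\F^s$ with $|Z|<2^s$. Then fewer than $2^s$ elements $x\in W$ have $\sigma_i(x)\in Z$ for at least $t$ values of $i$.
\item There is an $\F_2$-linear map $\chi:W\to\F_2$ such that, for every $J\subseteq\F$ with $|J|\le m$, some $w\in W$ has $\chi(w)=1$ and $\sigma_i(w)=0$ for all $i\in J$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A multilinear polynomial in $s$ variables has $2^s$ coefficients, so some nonzero multilinear $Q$ vanishes on $Z$. For $x$ as in the statement, $Q(x_0(Y),\dots,x_{s-1}(Y))$ has degree less than $t$ and at least $t$ roots, so it is zero. Reducing modulo $\Lambda$ shows that $x$ is a root in $W$ of $Q(T,T^2,T^4,\dots,T^{2^{s-1}})$. This is a nonzero polynomial in $T$ of degree less than $2^s$.

(b) It suffices to treat $|J|=m$. A map $\chi$ fails for $J$ only if it lies in the span of the $msr$ linear forms given by the bits of the $\sigma_i$, $i\in J$. So at most $q^m2^{msr}=2^{m(s+1)r}$ of the $2^{kr}$ linear maps fail for some $J$.
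\end{proof}

\paragraph{The tables.} Take $\Ext$ from Lemma~\ref{lem:ext} with $\ell=sr$, so that it applies to symbols and $D=\poly(a)$. A \emph{cell} is a triple $(i,e,\alpha)\in\F\times[D]\times\{0,1\}^a$, and $\alpha$ is its \emph{address}. Alice's input $A$ and Bob's input $B$ assign a string in $\{0,1\}^{2m}$ to every cell. All these strings are independent and uniform. Put $H_i(0)=0$, and for every symbol $\sigma\neq0$ put
\[
H_i(\sigma)=\bigoplus_{e\in[D]}\Big(A\big(i,e,\Ext(\sigma,e)\big)\oplus B\big(i,e,\Ext(\sigma,e)\big)\Big).
\]
Fixing $i$, $e$, one of the $2m$ bit positions, and one of $A,B$ gives a function $\{0,1\}^a\to\{0,1\}$, which we call a \emph{table}. There are $4mqD$ tables, and they are independent.

For $j\in[m]$, let $h_{ij}(\sigma)\in\{-1,0,1\}$ be bit $j$ of $H_i(\sigma)$ minus bit $m+j$. Define
\[
P_j(x)=1+\sum_{i\in\F}h_{ij}(\sigma_i(x)).
\]

\begin{definition}
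A \emph{solution} is an $x\in W\setminus\{0\}$ such that $P_j(x)\ne0$ for all $j\in[m]$.
\end{definition}

\paragraph{The graph.} Solutions always exist, because $\sum_x(-1)^{\chi(x)}\prod_jP_j(x)=0$ and the term $x=0$ equals $1$. We need a proof of this by path following. It works for every family $H=(H_i)$ of maps $\F^s\to\{0,1\}^{2m}$ with $H_i(0)=0$.

A \emph{node} is a pair $u=(x,I)$ with $x\in W$ and $I=(i_1,\dots,i_m)\in(\F\cup\{*\})^m$. We write $x(u)=x$. Let $\psi_j(x,i)=h_{ij}(\sigma_i(x))$ for $i\in\F$, and $\psi_j(x,*)=1$, so that $P_j(x)$ is the sum of the $\psi_j(x,\cdot)$. The \emph{sign} of $u$ is
\[
(-1)^{\chi(x)}\prod_{j=1}^m\psi_j(x,i_j),
\]
and $u$ is \emph{live} if its sign is nonzero. We pair the live nodes in two ways.

\begin{enumerate}[nosep]
\item Let $w_I$ be a vector given by Lemma~\ref{lem:code}(b) for the set of entries of $I$ that lie in $\F$, found by Gaussian elimination. The \emph{first partner} of $(x,I)$ is $(x+w_I,I)$.
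\item Suppose that some $P_j(x)$ is zero, and take the least such $j$. Then $\psi_j(x,\cdot)$ takes the values $1$ and $-1$ equally often. Match the indices of the two kinds in increasing order. The \emph{second partner} of $(x,I)$ is obtained by replacing $i_j$ with its match.
\end{enumerate}

\noindent Both pairings are involutions that reverse the sign. The directed graph $\Gamma(H)$ has an arc from each positive node to its first partner, and from each negative node to its second partner, if it has one. We encode nodes by strings of $\nu=\poly(a)$ bits, where $\nu\ge a$, and leave all other strings isolated. An \emph{endpoint} is a vertex incident to exactly one arc.

\begin{lemma}\label{lem:graph}
The graph $\Gamma(H)$ has no loops, and its in-degrees and out-degrees are at most one. Moreover:
\begin{enumerate}[label=(\alph*),nosep]
\item The node $o=(0,(*,\dots,*))$ is an endpoint with an outgoing arc. For every other endpoint $u$, the element $x(u)$ is a solution.
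\item Whether $(u,v)$ is an arc depends only on the values $H_i(\sigma_i(x(u)))$ for those $i$ with $\sigma_i(x(u))=\sigma_i(x(v))$.
\item The neighbors of a vertex can be computed by a circuit of size $\poly(a)$ made of Boolean gates and \emph{table gates}, each of which evaluates one fixed table.
\end{enumerate}
\end{lemma}
\begin{proof}
At a live node, one pairing supplies the outgoing arc and the other supplies the incoming arc. So the endpoints are the live nodes with no second partner, that is, those at which no $P_j(x)$ vanishes. The only live node with $x=0$ is $o$, and it is positive. This gives the degree bounds and (a).

For (b), an arc between first partners depends only on the sign of $u$. The sign reads $H_i$ only for entries $i$ of $I$, and for these $\sigma_i(w_I)=0$. Second partners have the same $x$, and no other pairs are ever arcs. Part (c) is immediate, with $\Lambda$ and $\chi$ hard-wired.
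\end{proof}

\section{Solutions Are Hard to Find}\label{sec:lower}

\begin{theorem}\label{thm:search}
Suppose that Alice and Bob exchange $C$ bits, and that the transcript determines an element of $W$. This element is a solution with probability at most $(C+1)\poly(a)/2^a$.
\end{theorem}

The idea is that a protocol can pin down about as many cells as it sends bits. These cells determine a large part of only few codewords. At the moment a codeword is about to become one of those few, most of its terms are still random, and it is very unlikely to be a solution.

\begin{proof}
We may assume that the protocol is deterministic and has exactly $C$ steps of one bit each.

\smallskip\noindent\emph{Step 1: typical inputs.} Let $J\subseteq\F$. Call a system of symbols $(\sigma_i)_{i\in J}$ \emph{balanced} if
\[
\Big|\sum_{i\in J}h_{ij}(\sigma_i)\Big|\le\sqrt q\qquad\text{for at least $m/2$ values of $j$.}
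\]
Call the input \emph{typical} if every system with $|J|<t$ is balanced.

For a fixed system, the variables $h_{ij}(\sigma_i)$ are independent, have mean zero, and lie in $[-1,1]$. By Hoeffding's inequality, a given $j$ violates the bound with probability at most $2e^{-q/2t}\le2e^{-s^4/4}$. So the system is unbalanced with probability at most $2^m(2e^{-s^4/4})^{m/2}=e^{-\Omega(s^{13})}$. There are at most $(q^{s+1}+1)^t=e^{O(s^{12}\log s)}$ systems. Hence the input is typical except with probability $2^{-s}$.

\smallskip\noindent\emph{Step 2: a single codeword.} Fix $x$ and a set $J$ with $|J|<t$. Consider any distribution of inputs under which the values $H_i(\sigma_i(x))$ for $i\notin J$ are uniform, independent of each other, and independent of the values for $i\in J$. We claim that
\begin{equation}\label{eq:single}
\Pr\big[(\sigma_i(x))_{i\in J}\text{ is balanced and $x$ is a solution}\big]\le p_0:=e^{-\Omega(s^{3/2})}.
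\end{equation}
Condition on balanced values for $i\in J$, and let $b=q-|J|\ge q/2$. The sums $\sum_{i\notin J}h_{ij}(\sigma_i(x))$ are independent for different $j$, and each is distributed as $\mathrm{Bin}(2b,1/2)-b$. By Stirling's formula, such a variable equals any given integer of absolute value at most $\sqrt q+1$ with probability $\Omega(1/\sqrt q)$. So at least $m/2$ of the $P_j(x)$ vanish independently, each with probability $\Omega(1/\sqrt q)$. Since $m/\sqrt q=\Omega(s^{3/2})$, this proves \eqref{eq:single}.

\smallskip\noindent\emph{Step 3: fixed cells.} Let $\delta=1/(qD)$. For the analysis we attach a \emph{state} to each moment of the execution. It consists of a rectangle $\mathcal A\times\mathcal B$ that contains the input, and a set of \emph{fixed} cells for each party. Alice's other cells are \emph{free}. We maintain that all members of $\mathcal A$ agree on her fixed cells, and that $\mathcal A$ is \emph{dense}: for $A$ uniform on $\mathcal A$, any set $S$ of free cells and any pattern $y$,
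\[
\Pr[A_S=y]\le2^{-(2m-\delta)|S|}.
\]
The same holds for Bob. Initially the rectangle contains all inputs and no cell is fixed.

When Alice sends a bit, we restrict $\mathcal A$ accordingly and partition it as follows. Take an inclusion-maximal set $S$ of free cells, possibly empty, on which some pattern $y$ has probability at least $2^{-(2m-\delta)|S|}$ in the remaining set. Split off the part $\{A_S=y\}$, declare $S$ fixed in that part, and repeat on the remainder. Each part is dense, by maximality. The new state uses the part that contains the actual input, and Bob's side is unchanged. Bob's steps are symmetric. Conditioned on the history of states, the input is uniform on the current rectangle.

Define the \emph{deficiency} of $\mathcal A$ as $2m\cdot\#\{\text{free cells}\}-\log|\mathcal A|$. It starts at zero and is never negative. Sending a bit raises it by at most $1$ in expectation. Passing to a part changes it by at most $\log(1/p)-\delta|S|$, where $p$ is the fraction of the set that remained when this part was split off. The expectation of $\log(1/p)$ is at most $\int_0^1\log(1/p)\,dp<2$. Therefore the expected total number of fixed cells at the end is at most $3C/\delta$. By Markov's inequality, this number exceeds $2^a/4$ with probability at most $12qDC/2^a$.

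\smallskip\noindent\emph{Step 4: dangerous codewords.} In a given state, let $U$ be the set of addresses of the cells fixed by either party, and let
\[
Z=\{0\}\cup\{\sigma:\Ext(\sigma,e)\in U\text{ for all }e\}.
\]
Call $x\neq0$ \emph{dangerous} if $\sigma_i(x)\in Z$ for at least $t$ values of $i$. Initially no $x$ is dangerous, and a dangerous $x$ stays dangerous. As long as $|U|\le2^a/4$, Lemma~\ref{lem:ext} gives $|Z|\le2^{2a}<2^s$. So fewer than $2^s$ elements are dangerous, by Lemma~\ref{lem:code}(a).

Fix a history of states up to some step, and an $x\neq 0$ that was not dangerous just before this step. We claim that, conditioned on this history,
\begin{equation}\label{eq:danger}
\Pr[\text{the input is typical and $x$ is a solution}]\le2p_0 .
\end{equation}
Say that Alice spoke, and fix her input. Let $J$ be the set of $i$ with $\sigma_i(x)\in Z$ before the step, so that $|J|<t$. Bob's side did not change in the step. Hence, for each $i\notin J$, one of the cells $(i,e,\Ext(\sigma_i(x),e))$ is still free for Bob.

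The values $H_i(\sigma_i(x))$ read at most $qD$ cells in all, and different $i$ read different cells. If Bob's free cells among these were uniform, then \eqref{eq:single} would apply. By density, their actual joint distribution is pointwise at most $2^{\delta qD}=2$ times the uniform one. A typical input makes $(\sigma_i(x))_{i\in J}$ balanced, so \eqref{eq:danger} follows. The same argument proves \eqref{eq:danger} for a final state and an $x$ that is not dangerous in it.

Now apply \eqref{eq:danger} to each $x$ at the step where it becomes dangerous, provided that $|U|\le2^a/4$ after that step. On any history this happens fewer than $2^s$ times. Apply it once more to the output, if the output is nonzero and not dangerous. The probability that the output is a solution is then at most
\[
2^{-s}+\frac{12qDC}{2^a}+2p_0(2^s+1)\le\frac{(C+1)\poly(a)}{2^a}.\qedhere
\]
\end{proof}

\section{From the Path to a Vector Field}\label{sec:field}

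We next build a field that follows the paths of a graph inside thin tubes and points in a default direction elsewhere, as in \cite{HPV89,Rub15}. We include a proof because part (d) below is essential for independence. \emph{Rounding} a coordinate means replacing it by the nearer of $0$ and $1$. Norms are Euclidean.

\begin{lemma}\label{lem:field}
Let $d=2\nu+2$ and $X=[-1,2]^d$. There are an absolute constant $L\ge1$ and, for each ordered pair $(u,v)$ of distinct strings in $\{0,1\}^\nu$, a set in $\mathbb R^d$ called its \emph{zone}, with the following property. Let $\Gamma$ be a loopless directed graph on $\{0,1\}^\nu$ with in-degrees and out-degrees at most one, and let $o$ be an endpoint with an outgoing arc. Then there is a field $g=g_\Gamma:X\to\mathbb R^d$ such that:
\begin{enumerate}[label=(\alph*),nosep]
\item $g$ is $L$-Lipschitz.
\item $g_l(z)\le0$ if $z_l=2$, and $g_l(z)\ge0$ if $z_l=-1$.
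\item If $\|g(z)\|<1/\sqrt2$, then the first $\nu$ coordinates of $z$ round to an endpoint other than $o$.
\item The value $g(z)$ is determined by $o$ and by the arcs of $\Gamma$ whose zones contain $z$. Zones of pairs with no common vertex are at distance at least $1/2$.
\item The value $g(z)$ can be computed to within $1/\poly(\nu)$ in polynomial time, given the neighbors of the two vertices obtained by rounding the first two blocks of $\nu$ coordinates.
\end{enumerate}
\end{lemma}
\begin{proof}
The coordinates form two blocks of length $\nu$, a \emph{flag}, and a \emph{height}. Let $\mathbf e$ be the upward unit vector. The \emph{polygon} of $(u,v)$ lies at height $0$ and consists of the four segments
\[
(u,u,0)\xrightarrow{1}(u,v,0)\xrightarrow{2}(u,v,1)\xrightarrow{3}(v,v,1)\xrightarrow{4}(v,v,0).
\]
The zone of $(u,v)$ is the set of points within distance $1/4$ of its polygon. The first block equals $u$ on segments $1$ and $2$. The second block equals $v$ on segments $2$, $3$ and $4$. The first block equals $v$ on segment $4$. Segments of types $1$ and $3$ have different flags. It follows that polygons of pairs with no common vertex are at distance at least $1$.

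Take the polygons of all arcs of $\Gamma$, together with a vertical ray that descends to the point $(o,o,0)$ at height $0$. They form directed paths and cycles. Every segment has length at least $1$, and consecutive segments are orthogonal. Distinct arcs have distinct tails and distinct heads, so the observations above also show that non-consecutive segments are at distance at least $1$. In this comparison the ray behaves like segment $4$ of an arc into $o$.

Replace every corner by a tangent quarter circle of radius $1/10$. A ball of radius $1/10$ meets the resulting curve only along one segment, or along two orthogonal segments and the quarter circle that joins them. Hence a point $z$ within distance $3/100$ of the curve has a unique nearest point $\pi(z)$ on it. Both $\pi(z)$ and the unit tangent $\tau$ at $\pi(z)$ are locally $O(1)$-Lipschitz in $z$.

Let $\rho$ be $100$ times the distance from $z$ to the curve, and let $\nn=100(\pi(z)-z)$. Define
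\[
g^{1}(z)=\begin{cases}
(1-\rho)\tau+\nn & \rho\le1,\\
(1-\rho)\tau+(2-\rho)\,\nn/\rho & 1\le\rho\le2,\\
(\rho-3)\tau+(\rho-2)\mathbf e & 2\le\rho\le3,\\
\mathbf e & \rho\ge3.
\end{cases}
\]
At heights up to $1$, set $g=g^1$. At a height $y\in[1,2]$, measure $\rho$ and $\nn$ relative to the ray; for $\rho\le3$ this agrees with the previous definition. There set $g=g^1$ if $\rho\le1$, and $g=(2-y)g^1+(y-1)\nn/\rho$ if $\rho\ge1$. In the latter case $\tau=-\mathbf e$, and $g$ is a convex combination of $\mathbf e$ and the horizontal unit vector $\nn/\rho$ that points to the ray.

The pieces agree where they meet, which gives (a). For (b), note that $g=\mathbf e$ on the bottom face, and that $g$ has no upward component on the top face. The side faces are far from the curve, so there $g$ is a convex combination of $\mathbf e$ and a vector that points to the ray.

For (c), suppose that $\rho\ge3$ or that $\pi(z)$ is not an end of the curve. In the second case $\nn\perp\tau$, and $\langle-\tau,\mathbf e\rangle\ge0$ because the curve never rises. So $g(z)$ is always a convex combination of two unit vectors with nonnegative inner product, and $\|g(z)\|\ge1/\sqrt2$. Every remaining $z$ is within $3/100$ of a point $(w,w,0)$ at height $0$, where $w\neq o$ is an endpoint.

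Finally, $g(z)$ depends only on the ray and on the part of the curve within $3/100$ of $z$. This part is determined by the segments within $13/100$ of $z$, which gives (d). If such a segment has type $1$ or $2$, its arc leaves the rounding of the first block of $z$. If it has type $3$ or $4$, its arc enters the rounding of the second block. This gives (e).
\end{proof}

We apply the lemma to $\Gamma(H)$, and we set $\zeta=1/(4\sqrt d)$. By Lemmas~\ref{lem:graph}(a) and~\ref{lem:field}(c),
\begin{equation}\label{eq:decode}
\text{if $|g_l(z)|\le\zeta$ for all $l$, then rounding $z$ yields a solution.}
\end{equation}

\section{Hardness Results for Independent Payoffs}\label{sec:nash}

\subsection{Many Players with Two Actions}

\begin{theorem}\label{thm:many}
There is a constant $c>0$ such that, for every $\eps<1/4$ and all sufficiently large $n$, there is a product prior on $n$-player binary-action games with the following property. Every protocol that uses at most $2^{n^c}$ bits reaches an $\eps$-Nash equilibrium with probability at most $2^{-n^c}$.
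\end{theorem}

There is a difficulty here that does not arise in the worst case. Two players whose payoffs depend on the same random table are not independent. So each table must belong to a single player, who has only two actions and can report only one entry. We shall see that one entry per table is all that the field ever needs.

\begin{proof}
For $i\in\F$ and a symbol $\sigma$, let $\mathcal R_i(\sigma)$ be the union of the zones of all pairs $(u,v)$ of distinct nodes with $\sigma_i(x(u))=\sigma_i(x(v))=\sigma$. These sets do not depend on the tables. For fixed $i$, the sets for different symbols are at distance at least $1/2$, by Lemma~\ref{lem:field}(d). Let $\port_i(z)$ be the unique $\sigma$ whose set is at distance less than $1/4$ from $z$, and let it be $0$ if there is no such $\sigma$.

\smallskip\noindent\emph{The game.} Let $R=2d^3+1$. For each coordinate $l\in[d]$ there is a team of $R$ \emph{movers}. For each table there is one \emph{holder} and a team of $R$ \emph{echoes}. Each player has a \emph{target}, which is a Boolean function of the actions of the others. She gets payoff $1$ if her action equals her target, and $0$ otherwise.

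Let $\varphi:[0,1]\to[-1,2]$ equal $-1$ on $[0,0.3]$, equal $2$ on $[0.7,1]$, and be linear in between. A pure profile defines a point $\hat z\in X$, where $\hat z_l$ is $\varphi$ of the fraction of the movers in team $l$ who play $1$. The targets are as follows.
\begin{itemize}[nosep]
\item The target of the holder of a table with indices $(i,e)$ is the entry of her table at the address $\Ext(\port_i(\hat z),e)$.
\item The target of an echo is the action of her holder.
\item Each team of echoes reports a bit by majority. Taking the XOR of these reports over all $e$ and over $A$ and $B$ gives a string $y_i\in\{0,1\}^{2m}$. Let $\hat H_i(\sigma)=y_i$ for all $\sigma\ne0$, and $\hat H_i(0)=0$. The target of a mover in team $l$ is $1$ exactly when coordinate $l$ of $g_{\Gamma(\hat H)}(\hat z')$ is positive. Here $\hat z'$ is $\hat z$ recomputed with her own action replaced by $0$.
\end{itemize}
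The payoff of each holder depends only on her own table, and all other payoffs are fixed. So this is a product prior.

\smallskip\noindent\emph{Its equilibria.} Fix the tables and an $\eps$-Nash equilibrium. If a player's target takes a given value with probability at least $1-p>1/2$, then she plays the opposite action with probability at most $\eps/(1-2p)$.

Let $z_l$ be $\varphi$ of the expected fraction of team $l$ that plays $1$. Let $\mathcal O$ be the ball of radius $\zeta/L<1/8$ around $z$. The actions are independent, so by Hoeffding's inequality each of the $d$ fractions is within $1/(40Ld)$ of its mean, except with probability $e^{-\Omega(d)}$. As $\varphi$ has slope at most $7.5$, the point $\hat z$ and all the points $\hat z'$ then lie in $\mathcal O$.

Call $i$ \emph{active} if $\mathcal O$ meets some $\mathcal R_i(\sigma)$. In that case $\port_i=\sigma$ throughout $\mathcal O$. So each holder with index $i$ plays the entry at $\Ext(\sigma,e)$, except with probability $\eps+o(1)$. Each of her echoes plays that entry except with probability $\eps/(1-2\eps)+o(1)$. This is bounded away from $1/2$, because $\eps<1/4$. There are $\poly(d)$ teams of echoes, so with probability $1-o(1)$ all their majorities for active $i$ are correct. Then $\hat H_i(\sigma)=H_i(\sigma)$ whenever $\mathcal O$ meets $\mathcal R_i(\sigma)$.

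Consider a pair of nodes whose zone meets $\mathcal O$. By Lemma~\ref{lem:graph}(b), its presence as an arc depends only on values $H_i(\sigma)$ for which the zone lies in $\mathcal R_i(\sigma)$. We have just seen that $\hat H$ and $H$ agree on these values. So, by Lemma~\ref{lem:field}(d), with probability $1-o(1)$ the field $g_{\Gamma(\hat H)}$ agrees with $g=g_{\Gamma(H)}$ on $\mathcal O\cap X$.

Now suppose that $g_l(z)>\zeta$. Then $g_l>0$ on $\mathcal O\cap X$, so every mover in team $l$ has target $1$ with probability $1-o(1)$. Each of them plays $1$ with probability at least $1-\eps-o(1)\ge0.7$. Hence $z_l=2$, which contradicts Lemma~\ref{lem:field}(b). The case $g_l(z)<-\zeta$ is symmetric. By \eqref{eq:decode}, rounding $z$ yields a solution.

\smallskip\noindent\emph{The lower bound.} Alice can simulate the holders of the tables of $A$, and Bob those of $B$. The other players have no private information. In particular, once the coins are fixed, the transcript determines the strategies of the movers and hence $z$. By Theorem~\ref{thm:search}, a $C$-bit protocol succeeds with probability at most $(C+1)\poly(a)/2^a$.

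The game has at most $a^{c_0}$ players, for an absolute constant $c_0$. Given $n$, take $a=\lfloor n^{1/c_0}\rfloor$, add players with constant payoffs, and let $c=1/(2c_0)$.
\end{proof}

\begin{corollary}\label{cor:dyn}
Consider any uncoupled dynamic under the prior of Theorem~\ref{thm:many}. With probability at least $1-2^{-n^c/2}$, the players' mixed strategies fail to form an $\eps$-Nash equilibrium in every one of the first $2^{n^c/2}$ periods.
\end{corollary}
\begin{proof}
Stopping the dynamic at any one of these periods gives a protocol with at most $n2^{n^c/2}\le2^{n^c}$ bits. Apply Theorem~\ref{thm:many} and a union bound.
\end{proof}

\paragraph{Remark.} The same proof applies to any mixed profile computed from the public history, such as the expectations in Jordan's learning process. These expectations converge, but under this prior they take $2^{n^{\Omega(1)}}$ periods to form even an approximate equilibrium.

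\subsection{Two Players}

\begin{theorem}\label{thm:two}
There is a constant $c$ such that, for all sufficiently large $N$, there is a product prior on $N\times N$ games with the following property. Every protocol that reaches a $(\log N)^{-c}$-Nash equilibrium with probability at least $1/100$ uses at least $N^2/(\log N)^c$ bits.
\end{theorem}

This is tight up to the polylogarithmic factor. Announcing both matrices to precision $\eps/2$ takes $O(N^2\log(1/\eps))$ bits, after which both players can compute the same $\eps$-Nash equilibrium.

\begin{proof}
Let $a$ be even. We first build a game among $\poly(a)$ \emph{agents}, each belonging to Alice or to Bob, and then merge the agents of each player. The payoff of an agent will be a sum of pairwise interactions with agents of the other player. Set
\[
K=\lceil16Ld\rceil,\qquad M=\lceil12Ld/\zeta\rceil,\qquad\xi=\frac1{10KM},
\]
and consider a profile in which every agent has regret at most $\xi^2$. Certain agents output a bit. The \emph{value} $p_u$ of such an agent $u$ is the probability that this bit is $1$. A value is \emph{clean} if it is within $\xi$ of $0$ or $1$.

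\smallskip\noindent\emph{Gates.} A \emph{threshold agent} has two actions. She gets $0$ for action $0$, and for action $1$ she gets an affine function $f$ of the values of the other player's agents. Her value is at least $1-\xi$ if $f\ge\xi$, and at most $\xi$ if $f\le-\xi$. The choices $f=\frac12-p_u-p_v$ and $f=p_u-\frac12$ give a NOR gate and a copy gate, which map clean inputs to clean and correct outputs. Copy gates let us move a clean value to either side.

A gate for a table $T$ uses a \emph{reader}, who belongs to the owner of $T$, and a \emph{helper}, who belongs to the other player. Let $p_1,\dots,p_{a/2}$ and $p'_1,\dots,p'_{a/2}$ be the values of the two halves of the address. The helper chooses $\beta\in\{0,1\}^{a/2}$ and gets $\sum_j(2\beta_j-1)(2p'_j-1)$. The reader chooses $\alpha\in\{0,1\}^{a/2}$ and an output bit $b$, and gets
\[
\sum_j(2\alpha_j-1)(2p_j-1)+\tfrac12\,\mathbf 1[b=T(\alpha,\beta)].
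\]
Suppose that the inputs are clean. Then the correct $\beta$ beats all others by at least $1$, so the helper errs with probability at most $\xi^2$. The correct pair $(\alpha,b)$ then beats all others by at least $1/4$, so the reader errs with probability at most $4\xi^2\le\xi$. Thus the output is clean and correct.

\smallskip\noindent\emph{The feedback loop.} There are $M$ circuits, indexed by $\mu=0,\dots,M-1$. Circuit $\mu$ has output agents $y_{\mu,1},\dots,y_{\mu,d}$, who belong to Bob. Define $z\in X$ by
\[
z_l=-1+\frac3M\sum_\mu p_{y_{\mu,l}}.
\]
The inputs of circuit $\mu$ are threshold agents of Alice with $f=z_l-\theta_{\mu,\kappa}$, for $l\in[d]$ and $0\le\kappa<3K$, where
\[
\theta_{\mu,\kappa}=-1+\frac{\kappa M+\mu}{KM}.
\]
From these comparisons the circuit computes a point of $X$ within $1/K$ of $z$ in each coordinate. It evaluates $g$ at that point to within $\zeta/4$, and outputs the signs of the coordinates of the result. By Lemmas~\ref{lem:graph}(c) and~\ref{lem:field}(e), it needs only $\poly(a)$ gates.

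Distinct thresholds are more than $2\xi$ apart, so each $z_l$ is at distance less than $\xi$ from at most one of them. Therefore at least $M-d$ circuits have only clean and correct inputs. Each of these approximates $g(z)$ to within $L\sqrt d/K+\zeta/4\le\zeta/2$. If $g_l(z)>\zeta$, they all output $1$ in coordinate $l$, and so $z_l\ge2-3(d/M+\xi)$. Parts (a) and (b) of Lemma~\ref{lem:field} then give $g_l(z)\le3L(d/M+\xi)\le\zeta/2$, a contradiction. The case $g_l(z)<-\zeta$ is symmetric. By \eqref{eq:decode}, rounding $z$ yields a solution.

\smallskip\noindent\emph{Merging the agents.} Add idle agents so that each player has $n=\poly(a)$ of them. Apply an affine rescaling so that the payoff of agent $u$ is $\sum_vU_{uv}$, where each $U_{uv}\in[0,1]$ depends on the actions of $u$ and of the opposing agent $v$. The regret bound that we need is still $1/\poly(a)$.

An action of a player now consists of one of her agents and an action of that agent. If Alice chooses her agent number $u$ and Bob his agent number $v$, their payoffs are
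\[
\mathbf 1[u=v]+\lambda U^{\mathrm{Alice}}_{uv}\qquad\text{and}\qquad\mathbf 1[u\ne v]+\lambda U^{\mathrm{Bob}}_{vu},
\]
where $\lambda\le1/(8n^2)$. Consider a $\lambda^2$-Nash equilibrium, and let $\pi$ and $\pi'$ be the two distributions over agents. The regret bounds give
\[
\max_v\pi'_v\le\langle\pi,\pi'\rangle+2\lambda\qquad\text{and}\qquad\langle\pi,\pi'\rangle\le\min_u\pi_u+2\lambda .
\]
So $\max_v\pi'_v\le1/n+4\lambda$ and $\min_u\pi_u\ge1/n-4\lambda$. Hence both distributions are within $\ell_1$-distance $8n\lambda$ of uniform, and all their entries are at least $1/(2n)$.

Give each agent her conditional mixed strategy. Suppose that Alice's agent $u$ deviates, changing the expectation of $U_{uv}$ by $\Delta_v\in[-1,1]$. Alice's regret bound gives $\lambda\pi_u\sum_v\pi'_v\Delta_v\le\lambda^2$, and so
\[
\sum_v\Delta_v\le n(2n\lambda+8n\lambda)=10n^2\lambda .
\]
The same holds for Bob's agents. Thus, for a suitable $\lambda=1/\poly(a)$, every agent has the required regret. Halving the payoffs puts them in $[0,1]$ and changes the accuracy to $\lambda^2/2$.

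\smallskip\noindent\emph{The lower bound.} Alice's matrix depends only on $A$ and Bob's only on $B$, so the prior is a product. Each player has at most $2^{a/2}\poly(a)$ actions. Given $N$, take the largest even $a$ for which this bound is at most $N$, and duplicate actions to reach exactly $N$. Then $2^a\ge N^2/\polylog N$ and $\lambda^2/2\ge1/\polylog N$. Bob's strategy determines $z$, so after a successful protocol he can announce a solution with $\nu$ further bits. Theorem~\ref{thm:search} completes the proof.
\end{proof}

\section{Discussion}

Independence of the payoffs, a commonly known prior, and unlimited reasoning power do not suffice to bring the players to an approximate equilibrium in polynomial time. With two players they do not even save a polynomial factor over full disclosure. So no general convergence theorem for Bayesian learning can come with a polynomial rate, and any such rate must rest on assumptions about the prior that go beyond independence.

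Our bounds are weaker than the worst-case bounds in two respects. First, Theorem~\ref{thm:two} needs an error that tends to zero, although only polylogarithmically. We expect that this is an artifact of the proof:

\begin{conjecture}
There are a constant $\eps>0$ and product priors on $N\times N$ games under which reaching an $\eps$-Nash equilibrium requires $N^{\Omega(1)}$ bits.
\end{conjecture}

Second, the exponent $c$ in Theorem~\ref{thm:many} is small, while the worst-case complexity is $2^{\Omega(n)}$. We have not tried to optimize $c$, but our method cannot reach $c=1$ as it stands: for hardness $2^a$, the players must describe more than $a$ addresses of $a$ bits each. Is there a product prior that forces $2^{\Omega(n)}$ bits, or can independent players always reach an approximate equilibrium with $2^{o(n)}$ bits? The range $1/4\le\eps<1/2$ is also open. At $\eps=1/2$, uniform play is an $\eps$-Nash equilibrium of every binary-action game, and no communication is needed.

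\begin{thebibliography}{GGJL25}
\small
\bibitem[AF93]{AF93} N. Alon and Z. F\"uredi. Covering the cube by affine hyperplanes. \emph{European Journal of Combinatorics} 14, 1993.
\bibitem[BFS86]{BFS86} L. Babai, P. Frankl and J. Simon. Complexity classes in communication complexity theory. \emph{FOCS}, 1986.
\bibitem[BR17]{BR17} Y. Babichenko and A. Rubinstein. Communication complexity of approximate Nash equilibria. \emph{STOC}, 2017. arXiv:1608.06580.
\bibitem[CDT09]{CDT09} X. Chen, X. Deng and S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. \emph{Journal of the ACM} 56, 2009.
\bibitem[CS04]{CS04} V. Conitzer and T. Sandholm. Communication complexity as a lower bound for learning in games. \emph{ICML}, 2004.
\bibitem[DGP09]{DGP09} C. Daskalakis, P. W. Goldberg and C. H. Papadimitriou. The complexity of computing a Nash equilibrium. \emph{SIAM Journal on Computing} 39, 2009.
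\bibitem[FGG+26]{F+26} N. Fleming, M. G\"o\"os, Z. Guan, O. Korten, D. Mitropolsky, T. Pitassi, A. Riazanov, D. Sokolov, T. Yang and W. Yuan. TFNP in the random oracle model. arXiv:2611.05308, 2026.
\bibitem[GGJL25]{GGJL25} M. G\"o\"os, T. Gur, S. Jain and J. Li. Quantum communication advantage in TFNP. \emph{STOC}, 2025.
\bibitem[GM81]{GM81} A. M. Garsia and S. C. Milne. A Rogers--Ramanujan bijection. \emph{Journal of Combinatorial Theory, Series A} 31, 1981.
\bibitem[GPW17]{GPW17} M. G\"o\"os, T. Pitassi and T. Watson. Query-to-communication lifting for BPP. \emph{FOCS}, 2017.
\bibitem[GR18]{GR18} M. G\"o\"os and A. Rubinstein. Near-optimal communication lower bounds for approximate Nash equilibria. \emph{FOCS}, 2018. arXiv:1805.06387.
\bibitem[GUV09]{GUV09} V. Guruswami, C. Umans and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{Journal of the ACM} 56, 2009.
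\bibitem[HM10]{HM10} S. Hart and Y. Mansour. How long to equilibrium? The communication complexity of uncoupled equilibrium procedures. \emph{Games and Economic Behavior} 69, 2010.
\bibitem[HMC03]{HMC03} S. Hart and A. Mas-Colell. Uncoupled dynamics do not lead to Nash equilibrium. \emph{American Economic Review} 93, 2003.
\bibitem[HPV89]{HPV89} M. D. Hirsch, C. H. Papadimitriou and S. A. Vavasis. Exponential lower bounds for finding Brouwer fixed points. \emph{Journal of Complexity} 5, 1989.
\bibitem[Jor91]{Jor91} J. S. Jordan. Bayesian learning in normal form games. \emph{Games and Economic Behavior} 3, 1991.
\bibitem[Nas50]{Nash50} J. F. Nash. Equilibrium points in $n$-person games. \emph{Proceedings of the National Academy of Sciences} 36, 1950.
\bibitem[PV05]{PV05} F. Parvaresh and A. Vardy. Correcting errors beyond the Guruswami--Sudan radius in polynomial time. \emph{FOCS}, 2005.
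\bibitem[Rub15]{Rub15} A. Rubinstein. Inapproximability of Nash equilibrium. \emph{STOC}, 2015.
\bibitem[YZ22]{YZ22} T. Yamakawa and M. Zhandry. Verifiable quantum advantage without structure. \emph{FOCS}, 2022.
\end{thebibliography}

\end{document}
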